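\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\cd}{{\rm cd}}
\newcommand{\gd}{{\rm gdim}}

\begin{document}
\title{The sharp threshold for simple connectivity\\ of random clique complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the sharp threshold at which the fundamental group of the clique complex $X_\Gamma$ of a random graph $\Gamma\in G(n,p)$ vanishes. For an absolute constant $\delta>0$, asymptotically almost surely (a.a.s.),
$$\begin{array}{lll}
\pi_1(X_\Gamma)\mbox{ is infinite and has 2-torsion}&\mbox{if}& n^{-1/10}\ll np^3\le \frac4{27}-n^{-\delta},\\[3pt]
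\pi_1(X_\Gamma)=1&\mbox{if}& np^3\ge \frac4{27}+n^{-\delta}.
\end{array}$$
We also extend the theorems of Costa, Farber and Horak on hyperbolicity, odd torsion and the Whitehead Conjecture to all $p\ll n^{-1/3}$. The same method proves the conjecture of Luria and Peled that $np^2=27/256$ is the sharp threshold for simple connectivity of the Linial--Meshulam 2-complex.
\end{abstract}

\section{Introduction}

Let $\Gamma\in G(n,p)$ be the Erd\H{o}s--R\'enyi random graph. The simplices of its \emph{clique complex} $X_\Gamma$ are the vertex sets of the complete subgraphs of $\Gamma$. We ask for which $p$ this complex is simply connected. Throughout, $f\ll g$ means $f/g\to0$.

Kahle \cite{Ka} showed that $X_\Gamma$ is a.a.s.\ simply connected when $np^3\gg\log n$. Babson \cite{Ba} showed that $\pi_1(X_\Gamma)$ is nontrivial and hyperbolic for $n^{\epsilon-1/2}\le p\le n^{-1/3-\epsilon}$. Costa, Farber and Horak described the group in more detail.

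\medskip\noindent{\bf Theorem} \cite{CFH}. {\it Fix $\epsilon>0$ and an odd prime $m$. The following hold a.a.s.
\begin{enumerate}
\item[(a)] If $p\ll n^{-11/30}$, then $\cd(\pi_1(X_\Gamma))\le2$.
\item[(b)] If $n^{-11/30}\ll p\ll n^{-1/3-\epsilon}$, then $\pi_1(X_\Gamma)$ has 2-torsion.
\item[(c)] If $p\ll n^{-1/3-\epsilon}$, then every subcomplex of $X_\Gamma$ has a hyperbolic fundamental group without $m$-torsion, and the aspherical subcomplexes of $X_\Gamma^{(2)}$ satisfy the Whitehead Conjecture.
\end{enumerate}}

Recently Cohen Antonir, Peled, Shapira, Tyomkyn and Zhukovskii \cite{CPSTZ} proved simple connectivity for $np^3\ge1+\epsilon$. To our knowledge the threshold has so far been located only between $n^{-1/3-\epsilon}$ and $(1+\epsilon)n^{-1/3}$, so that even its order of magnitude was open.

In the following results $\delta>0$ is a small absolute constant.

\medskip\noindent{\bf Theorem A} [Theorems \ref{upper} and \ref{lower}]. {\it If $np^3\ge\frac4{27}+n^{-\delta}$, then $X_\Gamma$ is simply connected a.a.s. If
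\begin{equation}\label{range}
p\gg n^{-11/30}\qquad\mbox{and}\qquad np^3\le\tfrac4{27}-n^{-\delta},
\end{equation}
then a.a.s.\ $\pi_1(X_\Gamma)$ maps onto an infinite hyperbolic group.}

\medskip The 2-torsion found in \cite{CFH} persists until the group disappears.

\medskip\noindent{\bf Theorem B} [Theorem \ref{lower}]. {\it In the range \eqref{range}, a.a.s.\ $\pi_1(X_\Gamma)$ has an element of order two. Hence its cohomological and geometric dimensions are infinite.}

\medskip The next two theorems remove the factor $n^{-\epsilon}$ from (c). The first treats all orders of torsion at once, and its range is best possible (Remark \ref{optimal}).

\medskip\noindent{\bf Theorem C} [Section \ref{s:torsion}]. {\it If $p\ll n^{-1/3}$, then a.a.s.\ every connected subcomplex of $X_\Gamma$ has a hyperbolic fundamental group in which every element of finite order has order at most two.}

\medskip\noindent{\bf Theorem D} [Section \ref{s:white}]. {\it If $p\ll n^{-1/3}$, then a.a.s.\ every connected subcomplex of an aspherical subcomplex of $X_\Gamma^{(2)}$ is aspherical.}

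\medskip The Linial--Meshulam complex $Y_2(n,p)$ has a complete 1-skeleton and contains each triangle independently with probability $p$. Babson, Hoffman and Kahle \cite{BHK} proved that it is not simply connected for $p\le n^{-1/2-\epsilon}$. Luria and Peled \cite{LP} proved that it is simply connected for $np^2\ge27/256+\epsilon$, and conjectured that this is sharp. We confirm their conjecture.

\medskip\noindent{\bf Theorem E} [Section \ref{s:LM}]. {\it If $np^2\le\frac{27}{256}-n^{-\delta}$, then $\pi_1(Y_2(n,p))$ is infinite a.a.s.}

\medskip
Theorem A also bears on the main problem of \cite{CPSTZ}. It is shown there that a weakly $K_3$-saturated spanning tree of $\Gamma$ forces $X_\Gamma$ to be simply connected, and that such a tree exists a.a.s.\ when $np^3\ge1+\epsilon$. The threshold for such a tree therefore has order exactly $n^{-1/3}$.

The constant $27/4$ is the growth rate of planar triangulations without separating triangles. Above the threshold we fill every 4-cycle with such a triangulation, adapting the use of Janson's inequality in \cite{LP}. Below the threshold we must exclude all null-homotopies, including those that use a face many times. Following \cite{BHK,Ba,CF,CFH}, we sort faces by their multiplicity in a van Kampen diagram and then apply Gromov's local-to-global principle. There are three new ingredients. We count singular complexes of polynomial size with the exact exponential rate. We weight multiplicities by the concave function $m^{3/4}$, which absorbs the errors in that count and gives a subquadratic isoperimetric inequality. Finally, we cone off the tori and similar subcomplexes that appear when $p$ has order $n^{-1/3}$.

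Two things are left open. We say nothing about the window $|np^3-4/27|<n^{-\delta}$. Also, when $p$ has order exactly $n^{-1/3}$, we exclude odd torsion only in a quotient of $\pi_1(X_\Gamma)$.

We end with terminology. A \emph{2-complex} is a finite simplicial complex of dimension at most two, with $v$ vertices, $e$ edges and $f$ faces. We identify a set of faces with the pure complex it generates. The \emph{degree} of an edge is the number of faces containing it. For a pure complex $T$, let $\partial(T)$ be the number of edges of degree one, let $h(T)=\sum_e\max\{\deg e-2,0\}$, and let $s(T)$ be the number of classes of faces connected through edges. Put
$$q(T)=\partial(T)+h(T)+s(T)+|\chi(T)|,\qquad \rho(T)=3v(T)-e(T).$$
Since $2e-3f=\partial-h$, we have
\begin{equation}\label{euler}
\rho=3\chi+\partial-h,\qquad v=\chi+\tfrac12(f+\partial-h).
\end{equation}
A \emph{pocket} of $T$ is a disc $B\subset T$, bounded by a 3-cycle, which has interior vertices and contains every face of $T$ incident to them. Each face and each interior edge of a pocket has an interior vertex. We call $T$ \emph{$q$-clean} if $q(T)\le q$ and some set of at most $q$ vertices meets the interior of every pocket.

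Betti numbers are rational unless stated otherwise. The letter $C$ and the symbol $O(\cdot)$ denote absolute constants, independent of $\delta$.

\section{The containment problem for large complexes}

\subsection{Counting surfaces}

We use the following classical formulas; see \cite[\S2.1]{AS}. Let $x=2/27$. For $\ell\ge2$ let $Z_\ell$ be the sum of $x^w$ over the rooted loopless triangulations of an $\ell$-gon, where $w$ is the number of interior vertices. Multiple edges are allowed, and $Z_2$ includes the \emph{degenerate bigon}, whose two sides are glued together. Then
\begin{gather}
Z_\ell=\frac{(2\ell-4)!}{(\ell-2)!\,\ell!}\Big(\frac94\Big)^{\ell-1}\asymp9^\ell\ell^{-5/2},\qquad Z_2=\frac98,\notag\\
Z_\ell=\mathbf 1_{\ell=2}+xZ_{\ell+1}+\sum_{a=2}^{\ell-1}Z_aZ_{\ell+1-a}.\label{tutte}
\end{gather}
The sum of $(27/256)^w$ over the simplicial triangulations of a triangle is $32/27$. In this sum and in $Z_2$, the terms with $w>N$ contribute $O(N^{-3/2})$.

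In the next lemma a \emph{surface} is a compact surface glued from triangles. It may be disconnected or non-orientable, but every component has nonempty boundary. We order the boundary circles and distinguish an oriented edge on each, which rules out automorphisms.

\begin{lemma}\label{surfaces}
Let $N\ge2$ and $q\ge1$. Each of the following sums, taken over surfaces with at most $N$ faces and $\partial+|\chi|\le q$, is at most $N^{Cq}$:
$$\sum_{\rm loopless}\Big(\frac2{27}\Big)^w,\qquad\sum_{\rm simplicial}\Big(\frac{27}{256}\Big)^w,\qquad\sum_{\substack{\rm simplicial,\\ \rm no\ pockets}}\Big(\frac4{27}\Big)^w.$$
\end{lemma}

\begin{proof}
For the first sum we use peeling, as in \cite{Tu,An}, and allow degenerate bigons as components. Consider the distinguished edge of the first boundary circle, which has length $\ell$. If it belongs to a degenerate bigon, delete that component. Otherwise remove the adjacent triangle. If its third vertex $z$ is on the boundary, split $z$ in two, and leave a degenerate bigon in place of any other side that was a boundary edge. There are four cases.
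\begin{enumerate}
\item $z$ is interior, and the length becomes $\ell+1$.
\item $z$ is on the same circle, which splits into circles of lengths $a$ and $\ell+1-a$, with $2\le a\le\ell-1$.
\item $z$ is on the same circle, the triangle is attached with a twist, and the length becomes $\ell+1$.
\item $z$ is on another circle, of length $\ell'$, and the two merge into a circle of length $\ell+\ell'+1$.
\end{enumerate}
Choose new distinguished edges by a fixed rule and repeat until nothing is left. The initial lengths and the list of $O(N)$ moves determine the surface, and exactly $w$ moves have type 1.

The number of boundary circles minus $\chi$ starts at most at $q$ and ends at $0$. Moves of types 3 and 4 lower it, and the other moves preserve it. So there are at most $q$ moves of types 3 and 4, and their times and descriptions can be fixed in $N^{O(q)}$ ways. Give weight $x$ to moves of type 1 and weight $1$ to the others, and consider the product $\prod Z_{\ell_i}$ over the current circles. By \eqref{tutte}, summing with these weights over deletions and moves of types 1 and 2 preserves the product. A move of type 3 or 4 multiplies it by at most $N^{O(1)}$. By induction on the number of moves, the total weight is at most $N^{O(q)}$ times the initial product, which is $e^{O(q)}$. There are at most $2^q$ initial lists of lengths, so the first bound follows.

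The other two bounds follow by Tutte's substitution method. A surface $\Sigma$ in question has $3w+O(q)$ edges and $2w+O(q)$ faces, and a cycle in it bounds at most one disc.

If $\Sigma$ is simplicial, replace each edge by a loopless triangulated bigon with at most $N$ interior vertices. Every 2-cycle of the result lies in one of these bigons. We can therefore recover $\Sigma$ by collapsing the maximal discs bounded by 2-cycles. The surfaces obtained from $\Sigma$ have $O(N^2)$ faces, and their total weight in the first sum is at least
$$e^{-O(q)}\big(\tfrac2{27}(\tfrac98)^3\big)^w=e^{-O(q)}\big(\tfrac{27}{256}\big)^w.$$
This proves the second bound.

If $\Sigma$ also has no pockets, replace each face by a simplicial triangulation with at most $N$ interior vertices. The faces of $\Sigma$ are then the maximal discs bounded by 3-cycles. The third bound follows from the second in the same way, since $\frac{27}{256}(\frac{32}{27})^2=\frac4{27}$.
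\end{proof}

\subsection{Counting complexes}

\begin{proposition}\label{count}
Let $N\ge2$ and $q\ge1$. There are at most $(256/27)^vN^{Cq}$ isomorphism types of pure 2-complexes $T$ with $v$ vertices, at most $N$ faces and $q(T)\le q$. At most $(27/4)^vN^{Cq}$ of them are $q$-clean.
\end{proposition}

\begin{proof}
If $T$ is $q$-clean, mark at most $q$ vertices meeting the interiors of all pockets. Delete the faces containing an edge of degree at least three; there are at most $3q$ of them. The remaining complex $T_0$ has $q(T_0)=O(q)$. \emph{Normalise} it, that is, replace each vertex by one copy for each component of its link. This gives a simplicial surface, possibly with closed components. Its Euler characteristic is at most $2s(T_0)$ and exceeds $\chi(T_0)$ by the number of added vertices. So only $O(q)$ vertices were added.

Now delete one face from each component, and one face at each copy of a vertex that was split, marked, or contained in a deleted face. Normalise again. We obtain a surface $\Sigma$ as in Lemma \ref{surfaces}, with $\partial+|\chi|=O(q)$. Its interior vertices are unmarked vertices of $T$, with the same stars as in $T$. Thus $w\le v$, and $\Sigma$ has no pockets if $T$ is $q$-clean. We recover $T$ by identifying boundary vertices of $\Sigma$ and adding $O(q)$ faces, which can be done in $N^{O(q)}$ ways. Apply Lemma \ref{surfaces}.
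\end{proof}

\subsection{Subcomplexes of $X_\Gamma$}

For the random complex we fix the parameters
$$\lambda=n^{3\delta},\qquad N=\lambda^{20},\qquad\eta=10^{-3}.$$
By Proposition \ref{count}, the expected number of $q$-clean complexes $U\subset X_\Gamma$ with $v$ vertices, at most $N^2$ faces and $\rho(U)=r$ is at most
\begin{equation}\label{moment}
N^{2Cq}\,(27np^3/4)^v\,p^{-r}.
\end{equation}

\begin{lemma}\label{first}
Let $np^3\le4/27-n^{-\delta}$. A.a.s., for all $q\ge1$, every $q$-clean $U\subset X_\Gamma$ with at most $N^2$ faces satisfies
\begin{equation}\label{two}
\rho(U)\ge-\eta q,\qquad f(U)\le n^{2\delta}q.
\end{equation}
If $p\ll n^{-1/3}$, then a.a.s.\ \eqref{two} holds for all pure $U$ with $q(U)\le q$ and at most $N^2$ faces, and no such $U$ has both $q(U)\le9$ and $\rho(U)\le0$.
\end{lemma}

\begin{proof}
By monotonicity assume $np^3=4/27-n^{-\delta}$. We have $v\le3N^2$ and $|r|\le3q$. If $r<-\eta q$, then \eqref{moment} is at most $N^{2Cq}n^{-\eta q/3}$. If $f(U)>n^{2\delta}q$, then $v\ge n^{2\delta}q/3$ by \eqref{euler}, and \eqref{moment} is at most $n^{O(q)}\exp(-n^\delta q/3)$. For small $\delta$, both bounds sum to $o(1)$ over $v$, $r$ and $q$.

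For $p\ll n^{-1/3}$, repeat the argument with $256/27$ in place of $27/4$. The expected number of $U$ with $q(U)\le9$ and $\rho(U)\le0$ is at most $\sum_{v\ge3}v^{O(1)}(256np^3/27)^v=o(1)$.
\end{proof}

\section{Simple connectivity above the threshold}

\begin{theorem}\label{upper}
If $np^3\ge4/27+n^{-\delta}$, then $X_\Gamma$ is simply connected a.a.s.
\end{theorem}

A triangulation of a square is \emph{irreducible} if it has an interior vertex and every 3-cycle bounds a face. Such a triangulation contains neither diagonal of the square. By Tutte \cite{Tu} (see also \cite{Fu}), the number of those with $k$ interior vertices is
$$\frac{4\,(3k)!}{k!\,(2k+2)!}\asymp(27/4)^kk^{-5/2}.$$
Put $k=\lceil n^{2\delta}\rceil$ and $K=5k+4$. Draw the graph of the cube in a square, and insert an irreducible triangulation with $k$ interior vertices into each of the five inner faces. We call the result a \emph{filling}. It has $K$ interior vertices and $3K+1$ interior edges.

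\begin{lemma}\label{cube}
A filling is irreducible, and each of its 4-cycles other than the boundary encloses at most $k$ vertices.
\end{lemma}

\begin{proof}
The cube has no 3-cycles, so every 3-cycle lies in one inner face. This gives irreducibility. The 4-cycles of the cube bound its faces. Any other 4-cycle $azcy$ has a vertex $z$ interior to an inner face $F$. If $y\in F$, the cycle lies in $F$. Otherwise $a$ and $c$ are corners of $F$. They are not opposite corners, since those have no common neighbour outside $F$. So they are adjacent, and the cycle bounds the union of the faces $azc$ and $ayc$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
All events used below are increasing, so assume $np^3=4/27+n^{-\delta}$. Fix a square on four of the $n$ vertices. Let $\mathcal F$ be the set of its fillings whose interior vertices carry distinct labels chosen among the other vertices. Then $|\mathcal F|\ge(27n/4)^KK^{-O(1)}$. By Janson's inequality \cite[Theorem 2.14]{JLR}, the probability that no member of $\mathcal F$ has all its interior edges in $\Gamma$ is at most $\exp(-1/(2\Theta))$, where
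$$\Theta=\max_{T\in\mathcal F}\ \sum_H p^{-|H|}\,\frac{|\{T'\in\mathcal F:T'\supset H\}|}{|\mathcal F|}$$
and $H$ runs over the nonempty sets of interior edges of $T$.

Let $H$ touch $u$ interior vertices, and put $d=3u-|H|$. Let $\bar H\subset T$ consist of $H$, the square, and the faces bounded by their 3-cycles. Call a side of an edge of $\bar H$ \emph{open} if it faces a triangle of $T$ outside $\bar H$, and let $b$ be the number of open sides. Then $b=2|H|+4-3f(\bar H)$, which gives $b=d+4-3\chi(\bar H)$. By irreducibility, each of the $b_1(\bar H)$ regions of $T\setminus\bar H$ has at least four open sides. Hence $b\le d+1+3b/4$, that is,
$$0\le b\le4(d+1).$$
We draw three conclusions.

(i) The open sides determine $H$. So there are at most $K^{O(d+2)}$ sets $H$ with a given $d$.

(ii) Let $T'\in\mathcal F$ contain $H$. Then $T'\supset\bar H$, and the other faces of $T'$ form a planar complex $R$ without pockets and with $q(R)=O(b)$. It has $K-u$ vertices outside $\bar H$ and at most $2b$ in $\bar H$. By Proposition \ref{count}, there are at most $(27n/4)^{K-u}K^{O(d+2)}$ such $T'$.

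(iii) If $d\le0$, then either $\bar H=T$, or $T\setminus\bar H$ is a single region bounded by a 4-cycle other than the square. By Lemma \ref{cube}, $u\ge K-k\ge k$.

Thus the sets with given $d$ and $u$ contribute at most $K^{O(d+2)}p^d(27np^3/4)^{-u}$ to $\Theta$. The terms with $d\ge1$ sum to at most $K^{O(1)}p$. By (iii), those with $d\in\{-1,0\}$ sum to at most $K^{O(1)}p^{-1}e^{-n^\delta}$. So $\Theta\le n^{-1/4}$, and a union bound shows that a.a.s.\ all 4-cycles of $\Gamma$ are null-homotopic in $X_\Gamma$.

A.a.s.\ any two vertices have at least $np^2/2$ common neighbours. Hence $\pi_1(X_\Gamma)$ is normally generated by cycles of length at most five. Moreover, a.a.s.\ for all distinct $a,c,d$ some common neighbour $z$ of $a,c$ is adjacent to some common neighbour $z'$ of $a,d$. Indeed, given the three neighbourhoods, the failure probability is $\exp(-\Omega(n^2p^5))=\exp(-\Omega(n^{1/3}))$. A 5-cycle $abcde$ is then filled by the loops $abcz$, $aedz'$, $zcdz'$ and $azz'$, all of length at most four.
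\end{proof}

\section{Uniform hyperbolicity}\label{s:hyp}

\subsection{Sparse pairs}

Let $X$ be a 2-complex and $E\subset X$ a graph, possibly empty. Let $E^*$ be the cone over $E$, empty if $E$ is. A face of $X$ is \emph{ordinary} if it has an edge outside $E$. For a set $S$ of ordinary faces put
$$S^+=X^{(1)}\cup E^*\cup S,$$
and let $\hat X$ be this complex when $S$ consists of all ordinary faces. The boundaries of the omitted faces contract in $E^*$. So for connected $X$ there is a natural homomorphism $\pi_1(X)\to\pi_1(\hat X)$, and its image is a free factor.

For a set $T$ of faces, let $\partial_E(T)$ count the edges of degree one outside $E$, and put
$$h_E(T)=\sum_{e\notin E}\max\{\deg e-2,0\}+\sum_{e\in E}\deg e,\qquad\chi_E(T)=\chi(T)-\chi(T\cap E).$$
If $U_0$ has 1-skeleton $E$, the count giving \eqref{euler} also gives
\begin{equation}\label{rel}
\rho(T\cup U_0)=\rho(U_0)+3\chi_E(T)+\partial_E(T)-h_E(T).
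\end{equation}
The \emph{$E$-components} of $T$ are its classes of faces connected through edges outside $E$, and $T$ is \emph{$E$-connected} if there is only one. Both $\partial_E$ and $h_E$ are additive over $E$-components. We call $T$ \emph{$E$-closed} if $\partial_E(T)=0$.

A set $T$ of ordinary faces is \emph{independent} if $H_2(T,T\cap E;\Q)=0$. A \emph{minimal cycle} is a minimal set that is not independent; it is $E$-connected and $E$-closed. An independent $E$-connected $T$ has $\chi_E\le1$, and $\chi_E\le0$ if it meets $E$.

A pocket of $T$ is \emph{removable} if its interior misses $E$ and its boundary bounds a face of $X$. If $T$ is independent, that face is ordinary and does not belong to $T$. Replacing the pocket by the face preserves $\partial_E$, $h_E$ and the homeomorphism type of $(T,T\cap E)$. Repeating this as long as possible gives a \emph{core} $T^\flat$. Each face of $T^\flat$ corresponds to a face or a removable pocket of $T$.

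\begin{definition}
The pair $(X,E)$ is \emph{$\lambda$-sparse} if every $E$-connected set $T$ of at most $N=\lambda^{20}$ ordinary faces has the following properties.
\begin{enumerate}
\item[(S1)] If $T$ is independent, then $h_E\le1.01\,\partial_E+0.1+\max\{\chi_E,3\chi_E\}$.
\item[(S2)] If $T$ is independent and $E$-closed, then it has no edge in $E$, and $h(T)\le2$ and $\chi(T)=1$.
\item[(S3)] If $T$ is a minimal cycle other than a sphere, then $h_E\le5$ and $\chi_E\ge0$. If in addition $T$ misses $E$, then $\chi_E\ge1$.
\item[(S4)] If $T$ is independent and a set $M$ of vertices meets the interior of every removable pocket, then $f(T)\le\lambda(\partial_E+|M|+1)$.
\end{enumerate}
\end{definition}

Let $A(\gamma)$ denote the \emph{area} of a null-homotopic edge loop $\gamma$ in $\hat X$, that is, the least number of faces in a van Kampen diagram for it. In a diagram of least area, two faces sharing an edge have different images. The following deterministic theorem is proved in the Appendix.

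\begin{theorem}\label{iso}
If $\lambda$ exceeds an absolute constant and $(X,E)$ is $\lambda$-sparse, then $A(\gamma)\le\lambda^4|\gamma|$ for every null-homotopic loop $\gamma$ in $\hat X$. In particular, each component of $\hat X$ has a hyperbolic fundamental group.
\end{theorem}

\subsection{Random clique complexes are sparse}

Assume the conclusions of Lemma \ref{first}. Call a pure complex $U\subset X_\Gamma$ \emph{exceptional} if it has no pockets and
$$\partial(U)=0,\quad s(U)=1,\quad b_2(U)\le1,\quad\rho(U)\le0,\quad f(U)\le N.$$
Then $\chi\le2$, and \eqref{two} gives $3\chi-h\ge-\eta(h+1+|\chi|)$. Therefore
$$0\le\chi(U)\le2,\quad h(U)\le6,\quad\rho(U)=0,\quad f(U)\le\lambda.$$
Choose a maximal family $E_1,E_2,\dots$ of vertex-disjoint exceptional complexes, and let $E$ be the union of their 1-skeleta.

\begin{theorem}\label{sparse}
If $np^3\le4/27-n^{-\delta}$, then a.a.s.\ $(X_\Gamma^{(2)},E)$ is $\lambda$-sparse. If $p\ll n^{-1/3}$, then a.a.s.\ $(Y,\emptyset)$ is $\lambda$-sparse for every subcomplex $Y\subset X_\Gamma^{(2)}$.
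\end{theorem}

\begin{proof}
Let $T$ be an $E$-connected set of at most $N$ ordinary faces with $b_2(T,T\cap E)\le1$. Suppose it meets $j$ of the $E_i$, and let $U$ be its union with them. Then $f(U)\le N^2$. The homology sequence of the pair gives $b_1(T,T\cap E)\ge j-1$, so $j\le2+|\chi_E|$. Hence
\begin{equation}\label{U}
\rho(U)=3\chi_E+\partial_E-h_E,\qquad q(U)\le\partial_E+h_E+10|\chi_E|+19.
\end{equation}
A pocket of $U$ containing a face of $E_i$ would lie in $E_i$, because $\partial(E_i)=0$. So every pocket of $U$ lies in $T$. It is removable, since every 3-cycle of $X_\Gamma$ bounds a face.

If $T$ has no removable pockets, then $\rho(U)\ge-\eta q(U)$. When $\chi_E\le1$, this and \eqref{U} imply the inequality in (S1). Passing to a core proves (S1) in general. For independent $T$ we now have $q(U)=O(\partial_E+1)$, so the second part of \eqref{two} gives (S4).

Let $T$ be as in (S2). If it meets $E$, then (S1) gives $h_E=\chi_E=0$. So it has no edge in $E$ and $\chi(T)\ge1$, while $\chi(T)\le1$ because $b_2(T)=0$. If $T$ misses $E$, then $T^\flat$ is not exceptional, by maximality of the family. Thus $3\chi-h\ge1$, which gives $\chi=1$ and $h\le2$.

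Let $T$ be a minimal cycle. Replace removable pockets by faces, as for a core. This can fail only if the new face is already present or is not ordinary. By minimality, $T$ is then a sphere, or a disc with $h_E=3$ and $\chi_E=1$, and (S3) holds. So assume $T$ has no removable pockets. If it meets $E$, then $\chi_E\le1$, and the inequality in (S1) gives $\chi_E\ge0$ and $h_E\le3$. Otherwise $T$ is not exceptional, so $3\chi-h\ge1$ with $\chi\le2$. This proves (S3).

If $p\ll n^{-1/3}$, then $E=\emptyset$ by Lemma \ref{first}. Properties (S1)--(S3) pass to subcomplexes. The same lemma gives the bound in (S4) without any hypothesis on pockets.
\end{proof}

\section{Topology of minimal cycles}\label{s:min}

In this section $(X,E)$ is $\lambda$-sparse. The first two lemmas are relative versions of results in \cite[\S5]{CFH} and \cite{Ba}. We give direct proofs.

\begin{lemma}\label{remove}
A minimal cycle $Z$ with at most $N$ faces contains a face $\sigma$ whose boundary is null-homotopic in $(Z-\sigma)^+$.
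\end{lemma}

\begin{proof}
This is clear for a sphere, so we may use (S3). Let $G$ be the graph of those edges of $Z$ that lie in $E$ or have degree at least three. All other edges have degree two. Each edge of $G$ contributes at least $1$ to $h_E\le5$, and has odd degree if it contributes exactly $1$. If $G$ had two independent cycles, it would be a square with a diagonal, and its five edges would be the edges of odd degree. This is impossible, because those edges form a cycle mod 2. So $b_1(G)\le1$.

Call the classes of faces of $Z$ connected through edges outside $G$ \emph{sheets}. Every $E$-closed subset of $Z$ is a union of sheets. We claim that for some $\sigma$ the set $Z-\sigma$ has no nonempty $E$-closed subset. If there is one sheet, any $\sigma$ will do.

Otherwise, restrict to each sheet the rational relative cycle supported on $Z$. By minimality, the boundary of each restriction is a nonzero multiple of the unique cycle $c$ of $G$. Any two sheets then support a 2-cycle. So there are exactly two sheets, and both contain $c$. If both were $E$-closed, every edge of $c$ would contribute at least $2$ to $h_E$, giving $h_E\ge6$. Hence one sheet is not $E$-closed, and we take $\sigma$ in the other. This proves the claim.

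Remove the interior of $\sigma$ from $Z$, and add $E^*$ if $Z$ meets $E$. By the claim, all remaining faces of $Z$ can be collapsed through edges outside $E$. So this connected complex is homotopy equivalent to a graph. Its Euler characteristic is nonnegative by (S3), so its fundamental group is trivial or $\Z$. The loop $\partial\sigma$ is rationally null-homologous in it, and therefore null-homotopic.
\end{proof}

\begin{lemma}\label{free}
Every set $W$ as in {\rm(S2)} is homotopy equivalent to a nonempty wedge of projective planes. For every set $S$ of at most $N$ ordinary faces, the fundamental group of each component of $S^+$ is a free product of copies of $\Z$ and $\Z_2$.
\end{lemma}

\begin{proof}
Since $h(W)\le2$ and the edges of odd degree form a cycle mod 2, all degrees are even. So all edges have degree two, except possibly one edge $ab$ of degree four. In that case the component of the link of $a$ containing $b$ is a figure eight. Split $a$ and $ab$ in two accordingly; this does not change the homotopy type. A complex whose edges all have degree two is a closed surface with some vertices identified. Hence $W$ is homotopy equivalent to a wedge of closed surfaces and circles. Since $b_1(W)=b_2(W)=0$, only projective planes occur.

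By Lemma \ref{remove} we may delete faces of $S$, preserving fundamental groups, until $S$ is independent. Then collapse faces through edges outside $E$ for as long as possible. The remaining $E$-components are as in (S2), so they meet one another and $E^*$ only in vertices. The result follows.
\end{proof}

\begin{lemma}\label{support}
Suppose a loop $\gamma$ uses at most $k$ distinct edges and is null-homotopic in $S^+$, where $|S|\le N$. Then it is null-homotopic in $S_0^+$ for some $S_0$ with $|S_0|\le4\lambda k$.
\end{lemma}

\begin{proof}
Choose $S_0$ of least size. It is independent by Lemma \ref{remove}. A diagram of least area for $\gamma$ in $S_0^+$ uses every face of $S_0$. Hence
\begin{equation}\tag{$*$}
\mbox{every edge of degree one of $S_0$ lies on $\gamma$ or in $E$.}
\end{equation}
Let $T$ be an $E$-component of $S_0$, containing $k_T$ edges of $\gamma$ outside $E$. Then $\partial_E(T)\le k_T$. If $k_T=0$, then $T$ has no edge in $E$, by (S2). The faces of the diagram lying over $T$ would then be adjacent only to one another, along all their sides, which is impossible in the plane. So $k_T\ge1$.

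Let $M$ be the set of endpoints of these $k_T$ edges. Suppose $M$ misses the interior of a removable pocket. Exchange one face of the pocket for the face spanning its boundary. The new set has the same size and $\gamma$ is still null-homotopic, but $(*)$ fails. This is a contradiction. So (S4) gives $f(T)\le4\lambda k_T$, and we sum over $T$.
\end{proof}

\section{Absence of odd torsion}\label{s:torsion}

\begin{theorem}\label{finite}
Under the hypotheses of Theorem \ref{iso}, with $\hat X$ connected, every element of finite order in $\pi_1(\hat X)$ has order at most two.
\end{theorem}

\begin{proof}
We use two standard facts. First, if loops in a simply connected simplicial 2-complex have area at most $K\ge1$ times their length, then geodesic triangles in its 1-skeleton are $O(K^2)$-slim. This is \cite[Theorem III.H.2.9]{BH}, with the constant made explicit in \cite{Du}. Second, a finite group acting on a graph with $D$-slim triangles has a vertex orbit of diameter $O(D+1)$; see \cite[Lemma III.$\Gamma$.3.3]{BH}.

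Let $g$ have order $m$. Apply these facts to the universal cover of $\hat X$, with $K=\lambda^4$. After a change of base point, the powers $g^i$ are represented by loops $w_i$ of length at most $\lambda^9$, with $w_m$ constant.

We claim that $w_1^iw_i^{-1}$ is null-homotopic in $S_i^+$ for some $S_i$ with $|S_i|\le8\lambda^{10}$. This is clear for $i=1$. By Theorem \ref{iso}, the loop $w_1w_iw_{i+1}^{-1}$ has area at most $3\lambda^{13}$. So $w_1^{i+1}w_{i+1}^{-1}$ can be contracted using at most $8\lambda^{10}+3\lambda^{13}\le N$ distinct ordinary faces. This loop uses at most $2\lambda^9$ distinct edges, so Lemma \ref{support} completes the induction.

Thus $w_1$ has finite order in $\pi_1(S_m^+)$. By Lemma \ref{free} its square is trivial there, and so $g^2=1$.
\end{proof}

Theorem C follows from Theorems \ref{sparse}, \ref{iso} and \ref{finite}.

\begin{remark}\label{optimal}
Both conclusions of Theorem C fail when $p=cn^{-1/3}$, for any constant $c>0$. A fixed graph all of whose subgraphs satisfy $e\le3v$ then appears in $\Gamma$ with probability bounded away from zero \cite[Theorem 3.9]{JLR}. This applies to any triangulated torus, by Euler's formula. It also applies to a triangulated Moore surface with fundamental group $\Z_3$ whose singular circle is a 3-cycle. Indeed, cutting along that circle shows that a subgraph with $i\ge1$ vertices on it and $u$ other vertices has at most $(3u+3i-3)+3$ edges, and the remaining subgraphs are planar.
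\end{remark}

\section{The Whitehead Conjecture}\label{s:white}

\begin{proof}[Proof of Theorem D]
We follow the scheme of \cite[\S6]{CFH}. Let $Y'\subset Y\subset X_\Gamma^{(2)}$ be connected, with $Y$ aspherical and $\pi_2(Y')\ne0$. By Theorems \ref{sparse} and \ref{iso}, loops in $Y'$ satisfy a linear isoperimetric inequality with constant $K=\lambda^4$. Under such an inequality there is a homotopically nontrivial simplicial map to $Y'$ from a sphere with at most $(16K)^2$ faces (\cite{CF}; see \cite[Lemma 6.4]{CFH}). Its image $S$ has at most $N$ faces and does not collapse to a graph.

If $S$ contains a minimal cycle, Lemma \ref{remove} gives a nonzero spherical class in $H_2(Y)$, a contradiction. Otherwise $S$ contains a set $W$ as in (S2). By Lemma \ref{free}, $\pi_1(W)$ is generated by involutions and $H_2(W;\Z_2)\ne0$. Since $\pi_1(Y)$ is torsion free, $W$ lifts to the universal cover of $Y$. This is impossible, as that cover is contractible and two-dimensional.
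\end{proof}

\section{2-torsion up to the threshold}\label{s:two}

\begin{theorem}\label{lower}
In the range \eqref{range}, a.a.s.\ $\pi_1(X_\Gamma)$ has an element of order two and maps onto an infinite hyperbolic group.
\end{theorem}

\begin{proof}
Let $P$ be a triangulation of the projective plane with 11 vertices, 30 edges and 20 faces in which every 3-cycle bounds a face \cite{HR}. Then $\rho(P)=3$. Every subgraph of $P$ has $e/v\le30/11$, by \cite[Theorem 2.8]{CFH}. Since $p\gg n^{-11/30}$, the second moment method shows that $X_\Gamma$ a.a.s.\ contains $\Omega(n^{11}p^{30})$ copies of $P$.

Let $\hat X$ be formed from the pair in Theorem \ref{sparse}. Call a copy of $P$ \emph{bad} if $\pi_1(P)\to\pi_1(\hat X)$ is trivial. We claim that a bad copy lies in an $O(1)$-clean complex $U\subset X_\Gamma$ with at most $N^2$ faces and $\rho(U)\le2$.

If $P$ meets some $E_i$, take $U=P\cup E_i$. Then $\rho(U)=3-\rho(P\cap E_i)\le2$, and the vertices of $P$ meet the interior of every pocket.

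Now let $P$ miss $E$, and put $F=E\cup P^{(1)}$. By Theorem \ref{iso}, a generator of $\pi_1(P)$ has area at most $11\lambda^4$. So there is a set $T$ of at most $N$ ordinary faces outside $P$ whose boundary mod 2 is a cycle in $E$ plus a cycle representing the generator of $H_1(P;\Z_2)$. Choose $T$ of least size. If a nonempty proper subset of $T$ had its boundary mod 2 in $F$, then that subset or its complement would be a smaller choice. Hence $T$ is $F$-connected and $F$-closed, and $H_2(T,T\cap F;\Z_2)=\Z_2$.

Suppose $T$ meets $j$ of the $E_i$, and let $U$ be the union of these with $P$ and $T$. Then $T\cap F$ has at least $j+1$ components, so $\chi_F(T)\le1-j$. Also $h_F(T)\ge4$, since $T$ contains a non-contractible cycle of $P$. By \eqref{rel},
$$\rho(U)=3+3\chi_F(T)-h_F(T)\le2.$$
A pocket of $U$ with no interior vertex in $P$ would lie in $T$. Replacing it mod 2 by the face spanning its boundary, and discarding that face if it lies in $P$ or is not ordinary, would make $T$ smaller. So $U$ is $q$-clean with $q=h_F(T)+10|\chi_F(T)|+O(1)$. The inequality $\rho(U)\ge-\eta q$ now forces $q=O(1)$. This proves the claim.

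Each such $U$ has at least 11 vertices and contains at most $N^{O(1)}$ copies of $P$. By \eqref{moment}, the expected number of copies of $P$ lying in such complexes is at most
$$N^{O(1)}(np^3)^{11}p^{-2}=N^{O(1)}p\cdot n^{11}p^{30}=o(n^{11}p^{30}).$$
So a.a.s.\ some copy is not bad. It gives an element of order two in $\pi_1(X_\Gamma)$ with nontrivial image in $\pi_1(\hat X)$.

Let $\bar\pi\ne1$ be the image of $\pi_1(X_\Gamma)$ in $\pi_1(\hat X)$. It is hyperbolic, being a free factor of a hyperbolic group. If it were finite, it would have exponent two by Theorem \ref{finite}. It would then be abelian, and $H_1(X_\Gamma;\Z_2)$ would be nonzero. But DeMarco, Hamm and Kahn \cite{DHK} proved that $H_1(X_\Gamma;\Z_2)=0$ a.a.s.\ when $np^2\ge(3/2+\epsilon)\log n$. Hence $\bar\pi$ is infinite.
\end{proof}

\section{The Linial--Meshulam model}\label{s:LM}

\begin{proof}[Proof of Theorem E]
Adding faces replaces the fundamental group by a quotient, so assume $np^2=27/256-n^{-\delta}$. We repeat the probabilistic arguments with
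$$\rho=2v-f=2\chi+\partial-h,$$
and with all conditions on pockets dropped. In \eqref{rel} and \eqref{U}, the term $3\chi_E$ becomes $2\chi_E$.

By the first bound of Proposition \ref{count}, the expected number of pure complexes $U$ with $q(U)\le q$, $v$ vertices, at most $N^2$ faces and $\rho(U)=r$ is at most $N^{2Cq}(256np^2/27)^vp^{-r}$. The proof of Lemma \ref{first} therefore gives \eqref{two} for all these complexes. Define exceptional complexes and $E$ as before. The proof of Theorem \ref{sparse} applies directly to each $T$, without replacing pockets. The only change is that $3\chi-h\ge1$ becomes $2\chi-h\ge1$, which again yields (S2) and (S3). So $(Y_2(n,p),E)$ is $\lambda$-sparse a.a.s., and Theorems \ref{iso} and \ref{finite} apply.

In Section \ref{s:two} take $P$ to be the projective plane with 6 vertices and 10 faces. It has $\rho(P)=2$, and all its nonempty subcomplexes have $\rho\ge2$. So a.a.s.\ there are $\Omega(p^{-2})$ copies of $P$. A bad copy lies in a complex $U$ with $q(U)=O(1)$ and $\rho(U)\le1$: if $P$ meets $E_i$, then $\rho(P\cup E_i)\le0$, and otherwise $\rho(U)=2+2\chi_F-h_F$ with $\chi_F\le1$ and $h_F\ge3$. The expected number of copies in such complexes is at most $N^{O(1)}p^{-1}=o(p^{-2})$. Thus $\bar\pi\ne1$. Finally, $H_1(Y_2(n,p);\Z_2)=0$ a.a.s.\ for $np\ge3\log n$, by Linial and Meshulam \cite{LM}. As before, $\bar\pi$ is infinite.
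\end{proof}

\appendix
\section{Appendix: Proof of Theorem \ref{iso}}

We use Gromov's local-to-global principle in the following form.

\begin{theorem}[{\cite[Theorem 3.11]{BHK}}]\label{ltg}
Let $K\ge4$. Suppose that, in a finite simplicial complex, every loop with $A(\gamma)\le44K^2$ satisfies $A(\gamma)\le K|\gamma|/44$. Then every null-homotopic loop satisfies $A(\gamma)\le K|\gamma|$.
\end{theorem}

The local input is a subquadratic inequality for a $\lambda$-sparse pair $(X,E)$.

\begin{proposition}\label{local}
If $\gamma$ is null-homotopic in $S^+$ and $|S|\le N$, then $A(\gamma)\le C\lambda^2|\gamma|^{4/3}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{iso} from Proposition \ref{local}]
If $A(\gamma)\le44\lambda^8$, the proposition applies, and
$$A(\gamma)=A(\gamma)^{1/4}A(\gamma)^{3/4}=O(\lambda^2\cdot\lambda^{3/2}|\gamma|).$$
For large $\lambda$ this is at most $\lambda^4|\gamma|/44$. Apply Theorem \ref{ltg} with $K=\lambda^4$.
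\end{proof}

It remains to prove Proposition \ref{local}. By Lemma \ref{remove} we may assume that $S$ is independent. From now on we write $\partial$ and $h$ for $\partial_E$ and $h_E$. The area $A$ is always measured in $\hat X$.

\subsection*{Tame subcomplexes}

A subcomplex of $S^+$ is \emph{tame} if every loop $\alpha$ in it that is null-homotopic in $S^+$ satisfies $A(\alpha)\le C_1\lambda|\alpha|$. Here $C_1$ is a large absolute constant.

An $E$-connected set $T\subset S$ is \emph{negative} if $\partial(T)\le\frac34h(T)$. By (S1), a negative set has $h\le12$, $\partial\le9$ and $|\chi(T)|\le10$. If it meets $E$, then (S1) forces $h=0$. So a negative set has no edge in $E$.

\begin{lemma}\label{tame}
The cone $E^*$, each face of $S$, each removable pocket of a subset of $S$, and each negative set are tame.
\end{lemma}

\begin{proof}
The first two cases are clear. A loop in a removable pocket decomposes into simple cycles and backtracks. A simple cycle of length $\ell$ bounds a disc in the pocket, and this disc is $E$-connected and independent. By (S4), its core is a disc with at most $\lambda(\ell+1)$ faces. So loops $\alpha$ in the pocket have area at most $2\lambda|\alpha|$.

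Let $T$ be negative, and let $\alpha$ be a loop in $T$ with a diagram $D$ of least area in $S^+$. Add to $T$ the ordinary faces in the image of $D$, and let $T'$ be the $E$-component containing $T$. Every new edge of $T'$ outside $E$ has degree at least two. So $\partial(T')\le\partial(T)$ and $h(T')\ge h(T)$. Thus $T'$ is negative and has no edge in $E$. Working inwards from the boundary of $D$, we see that all of $D$ maps into $T'$.

Let $T^\flat$ be a core of $T'$. It has at most $10\lambda$ faces, by (S4). Push $\alpha$ out of the pockets that were replaced. This costs area $O(\lambda|\alpha|)$ and does not lengthen the loop. So we may assume that $\alpha$ is a null-homotopic loop in $T^\flat$.

Since $h\le12$, the faces of $T^\flat$ fall into at most 36 classes connected through edges of degree two. Choose a spanning tree in the dual graph of each class, and let $G$ be the graph of the edges not crossed by these trees. Then $T^\flat$ is obtained from $G$ by attaching one polygon for each class. Hence $b_1(G)=O(1)$, and the attaching maps traverse each edge of $G$ at most 14 times. Contracting a spanning tree of $G$ gives a presentation of $\pi_1(T^\flat)$ of bounded size.

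This group is a free factor of $\pi_1(T'^+)$, so it is hyperbolic by Lemma \ref{free}. There are only finitely many presentations of bounded size, so one linear function bounds the Dehn functions of all those that occur. Each edge of $T^\flat$ is homotopic, across at most $10\lambda$ faces, to a path in $G$ spelling a word of bounded length. Each relator is filled by at most $10\lambda$ faces. Therefore $A(\alpha)=O(\lambda|\alpha|)$.
\end{proof}

\begin{lemma}\label{glue}
Colour the faces of a diagram $D$ for $\gamma$ in $S^+$ so that each colour class maps into a tame subcomplex. If $\beta$ edges of $D$ separate faces of different colours, then $A(\gamma)\le C_1\lambda(|\gamma|+2\beta)$.
\end{lemma}

\begin{proof}
Take the classes of faces of one colour connected through edges, and fill in their holes. The resulting discs are nested or have disjoint interiors, and the maximal ones cover all faces. The boundary of each maps into a tame subcomplex. The boundaries of the maximal discs have total length at most $|\gamma|+2\beta$. Replace each maximal disc by a diagram of least area in $\hat X$.
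\end{proof}

\subsection*{Weighted multiplicities}

Let $D$ be a diagram of least area for $\gamma$ in $S^+$, and put $\ell=|\gamma|$. For $\sigma\in S$, let $m(\sigma)$ be the number of faces of $D$ mapped to $\sigma$. Let $b(e)$ be the number of times $\gamma$ traverses the edge $e$. Adjacent faces of $D$ have different images, so
\begin{equation}\label{tri}
m(\sigma)\le b(e)+\sum_{\sigma'\supset e,\ \sigma'\ne\sigma}m(\sigma')\qquad(e\subset\sigma,\ e\notin E).
\end{equation}

For $t\ge1$ put $S_t=\{\sigma:m(\sigma)\ge t\}$. A \emph{piece of level $t$} is an $E$-component of $S_t$; pieces of different levels are regarded as distinct. Its \emph{ancestors} are the pieces of lower level containing it. A piece is \emph{good} if neither it nor any ancestor is negative. It is \emph{terminal} if it is negative and all its ancestors are good. Distinct terminal pieces have no edge in common.

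Put $m'(\sigma)=t-1$ if $\sigma$ lies in a terminal piece of level $t$, and $m'(\sigma)=m(\sigma)$ otherwise. Then $\{m'\ge t\}$ is the union of the good pieces of level $t$. For an edge $e$, let $m_1(e)\ge m_2(e)\ge\cdots$ be the values of $m'$ on the faces containing it, padded with zeros. We claim that
\begin{equation}\label{tri2}
m_1(e)\le m_2(e)+\sum_{i\ge3}m_i(e)+b(e)\qquad(e\notin E).
\end{equation}
If $e$ lies in no terminal piece, this is \eqref{tri}. Suppose it lies in a terminal piece $T$ of level $t$. The faces at $e$ outside $T$ have $m'=m\le t-1$. If $e$ has degree at least two in $T$, then $m_1=m_2$. Otherwise only the largest value was lowered, and \eqref{tri2} again follows from \eqref{tri}.

\begin{lemma}\label{J}
The sum $J$ of $\partial(T)+h(T)+1$ over all good pieces $T$ is $O(\ell^{4/3})$.
\end{lemma}

\begin{proof}
Put $\theta=3/4$ and $\omega_t=t^\theta-(t-1)^\theta$. By \eqref{tri2}, concavity and $m_i\le m_2$ for $i\ge3$,
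$$m_1^\theta-m_2^\theta\le b(e)^\theta+\theta\sum_{i\ge3}m_i^\theta\qquad(e\notin E).$$
The edge $e$ has degree one in $\{m'\ge t\}$ exactly when $m_2<t\le m_1$. It contributes to $h(\{m'\ge t\})$ the number of $i\ge3$ with $m_i\ge t$. Edges in $E$ contribute only to $h$. Summing over the edges, and writing $t(T)$ for the level of $T$, we get
$$\sum_{T\ \rm good}\omega_{t(T)}\big(\partial(T)-\theta h(T)\big)\le\sum_eb(e)^\theta\le\ell.$$
For a good piece, $\partial-\theta h\ge1/4$ by integrality, and $\partial-\theta h\ge0.24\,\partial-2.4$ by (S1). Hence $\partial+h+1=O(\partial-\theta h)$, and
$$\sum_{T\ \rm good}\omega_{t(T)}\big(\partial(T)+h(T)+1\big)=O(\ell).$$
If $t_*$ is the highest level of a good piece, this gives $t_*^\theta=\sum_{t\le t_*}\omega_t=O(\ell)$. So $\omega_t\ge\theta t_*^{\theta-1}=\Omega(\ell^{-1/3})$ for all $t\le t_*$, and the lemma follows.
\end{proof}

\begin{lemma}\label{nested}
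If two removable pockets of pieces share a face, then one contains the other.
\end{lemma}

\begin{proof}
Let $B$ and $B'$ be pockets of pieces of levels $t\le t'$ that share a face, and suppose $B'\not\subset B$. Let $\Phi$ be the set of interior edges of $B'$ separating a face of $B$ from a face outside $B$. It is nonempty. It lies on the boundary of $B$, since interior edges of $B$ have degree two in $S_t$. Every interior vertex of $B'$ has even degree in $\Phi$.

Take an edge of $\Phi$, with an endpoint $y$ interior to $B'$, and let $yab$ be the boundary of $B$. Then $ya,yb\in\Phi$. If $a$ or $b$ is interior to $B'$, then $ab\in\Phi$. Otherwise $ab$ is a boundary edge of $B'$. In either case $yab$ bounds a disc in $B'$. This disc is $B$, because $H_2(S;\Q)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Colour the faces of $S^+$ as follows. The cone $E^*$ gets one colour, and so does each terminal piece. Any other face is coloured by the largest removable pocket of a good piece that contains it, or by itself if there is none. This is well defined by Lemma \ref{nested}. Pull the colouring back to $D$. By Lemma \ref{tame}, each colour class maps into a tame subcomplex.

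We bound the number $\beta$ of edges of $D$ separating different colours, according to their image $e$. If some faces at $e$ have the same colour, then the contribution of $e$ is at most the sum of $m$ over the other faces at $e$. Edges at the apex of $E^*$ contribute nothing. Put
$$H=\sum_{T\ \rm good}h(T)=\sum_{e\notin E}\sum_{i\ge3}m_i(e)+\sum_{e\in E}\sum_{i\ge1}m_i(e),$$
so that $H\le J$. There are four cases.

\emph{1. The edge $e$ lies in $E$.} It belongs to no terminal piece, so it contributes at most $\sum_im_i(e)$. The total is at most $H$.

\emph{2. The edge $e$ lies in a terminal piece $T$ of level $t$.} It contributes at most $\sum_{i\ge3}m_i(e)$, plus $t-1$ if it has degree one in $T$. Since $T$ is negative,
$$(t-1)\partial(T)\le(t-1)h(T)\le\sum_{e\subset T}\sum_{i\ge3}m_i(e).$$
The total is at most $2H$.

\emph{3. The edge $e$ lies in no terminal piece, and is interior to a removable pocket of a good piece.} The two faces of the pocket at $e$ have the two largest multiplicities, and they have the same colour by Lemma \ref{nested}. So $e$ contributes at most $\sum_{i\ge3}m_i(e)$. The total is at most $H$.

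\emph{4. All other edges.} Such an edge contributes at most $\sum_im_i(e)$, which is the sum of its degrees in the good pieces. It has the same degree in a good piece $T$ as in a core $T^\flat$. By (S4), the total is at most $3\sum_Tf(T^\flat)\le3\lambda J$.

Thus $\beta=O(\lambda J)=O(\lambda\ell^{4/3})$ by Lemma \ref{J}, and Lemma \ref{glue} gives $A(\gamma)=O(\lambda^2\ell^{4/3})$.
\end{proof}

\end{document}
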